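\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mprob}{\mathbb{P}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\betahat}{\widehat{\beta}}
\newcommand{\betastar}{\beta^*}
\newcommand{\ahat}{\widehat{a}}
\newcommand{\bhat}{\widehat{b}}
\newcommand{\inprod}[2]{\langle #1,\,#2\rangle}
\newcommand{\Adv}{\operatorname{Adv}}
\newcommand{\Soft}{\mathcal{S}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\begin{document}

\begin{center}
{\bf\LARGE The exact polynomial-time error of\\[4pt] high-dimensional robust regression}

\vspace*{.2in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the smallest error that a tractable estimator can attain, including its constant, in $k$-sparse linear regression with $p$ standard Gaussian covariates and an arbitrary error law $P$. Suppose $2k\log(p/k)/n\to c$. The answer is the largest radius $r$ at which $r^2I(P*N(0,r^2))\le c$, where $I$ denotes Fisher information. The upper bound is unconditional and is attained by a thresholded gradient method that learns its loss from the residuals. The lower bound is an average-case reduction that loses nothing in the constant and covers every polynomial sparsity level. For Gaussian errors, it assumes the conjectured hardness of sparse PCA with a negative spike, at sample sizes polynomially far inside the hard regime. It follows that $2k\log(p/k)$ observations are necessary for stable recovery in polynomial time, and that above this threshold the optimal squared error is $\sigma^2c/(1-c)$. To our knowledge, this is the first reduction explaining the statistical--computational gap of sparse regression with an isotropic design. For other error laws, we assume a non-Gaussian version of the same conjecture, which we support with a low-degree bound.
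\end{abstract}

\section{Introduction}

The theory of robust regression, from Huber~\cite{HubRon09} onward, asks how the loss should be matched to the error distribution and what accuracy results. In high dimensions, the estimator must also be computable. Loh~\cite{Loh17} showed that regularized $M$-estimators with bounded, possibly nonconvex scores can be computed by a two-step method, and that they achieve error of order $\sqrt{k\log p/n}$ under heavy-tailed noise once $n\succsim k\log p$. She also showed that the right loss yields efficiency, provided $n\succsim k^2$ and all nonzero coefficients are large. This leaves two basic questions:
\begin{itemize}
\item[(a)] \emph{Sample size.} Does a tractable estimator really need $k\log(p/k)$ observations, and with what constant?
\item[(b)] \emph{Accuracy.} For a given error law, what is the smallest error that any tractable estimator can guarantee, with no condition on the size of the coefficients?
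\end{itemize}
Information theory does not settle either question. For Gaussian errors and equal nonzero coefficients, exhaustive search succeeds with about $2k\log(p/k)/\log(1+\mathrm{SNR})$ observations~\cite{GamZad22,ReeEtal19}, while known efficient methods need $2k\log(p/k)$ even when the signal-to-noise ratio is large. The evidence that this gap is real has come from the geometry of the least squares objective and from restricted classes of algorithms.

Our first contribution is a reduction that addresses both questions. Let $J(r)=r^2I(P*N(0,r^2))$. We show that if an estimator improves on the zero vector for signals of norm $r$ when
\begin{equation}
\label{EqnThreshold}
nJ(r)\le(2-\delta)\,k\log(p/k),
\end{equation}
then it can be used to find a hidden sparse direction from second- and higher-order information alone, with only $O(k\log p)$ observations. The latter task is believed to require about $k^2$ observations. A hardness assumption with polynomial slack therefore produces an exact constant.

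Our second contribution concerns that assumption. For Gaussian errors, we derive it from the conjectured hardness of the negatively spiked Wishart model~\cite{BanEtal20,DinEtal21,DinEtal24}. For general errors, we prove a low-degree bound that is uniform in $P$.

Our third contribution is a matching algorithm. It takes a bounded number of thresholded gradient steps and chooses a new loss at each step. It needs no moments, symmetry, or density for the errors, and it is not told $P$. We stress that the algorithm and the reductions are unconditional, whereas the resulting lower bounds are conditional.

\paragraph{Related work:}
Gamarnik and Zadik~\cite{GamZad22} identified the gap in (a) and related it to an overlap gap property. The closest result to ours is due to Bandeira et al.~\cite{BanEtal22}, who found the low-degree threshold for \emph{detection} with Gaussian errors and $k=p^a$; see also~\cite{ArpVen23}. Their constant tends to $2$ as $a\to0$, but it is smaller than $2$ for every $a>0$ and vanishes for $a\ge1/2$. They also showed that thresholding $X^Ty$ gives approximate recovery at the constant $2$. We obtain that constant for \emph{estimation}, for all $a<1$, by a reduction that applies to arbitrary algorithms.

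Earlier reductions to sparse regression without outliers use correlated designs~\cite{ZhaEtal14,KelEtal24,BuhEtal24}, or isotropic designs with too few observations to identify the signal~\cite{GupEtal24}. The idea of starting from a negative spike appears in~\cite{BreBre20,KelEtal24,BuhEtal24}. Rejection sampling is a standard tool in such reductions~\cite{BreBre20}, and we borrow the use of tests with a very small type I error from~\cite{DinEtal25}.

The fixed-point equation behind our answer is the sparse limit of the state evolution of approximate message passing~\cite{DonEtal11,Ran11}. Sharp minimax constants for Gaussian errors and $k\log p=o(n)$ appear in~\cite{SuCan16,GuoEtal24}. Smoothed Fisher information is used for location estimation in~\cite{GupEtal22}, and Feng et al.~\cite{FenEtal24} learn a convex loss by score matching in fixed dimension. Adaptation to the noise and its computational cost are also studied in~\cite{ComSch26,DiaEtal25}. \\

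Section~\ref{SecBackground} defines the models and assumptions. Section~\ref{SecMain} states the main theorem and the reductions, and Section~\ref{SecOpt} gives the algorithm. Examples follow in Section~\ref{SecExamples}. All proofs are in the appendices.

\paragraph{Notation:}
We write $\|\cdot\|$ for the Euclidean norm, $L=\log(p/k)$, and $e_S=\mathbf{1}_S/\sqrt{k}$ for a set $S$ of size $k$. The map $\Soft_\lambda$ is coordinatewise soft thresholding at level $\lambda$, and $\mathcal{H}_k$ keeps the $k$ entries of largest magnitude. Limits are taken as $p\to\infty$. Algorithms may be randomized. Real arithmetic, Gaussian and uniform draws, and evaluations of the scalar functions that we specify have unit cost.

\section{Background and problem setup}
\label{SecBackground}

We observe $n$ i.i.d.\ pairs from the model
\begin{equation}
\label{EqnModel}
y_i=x_i^T\betastar+\epsilon_i,\qquad x_i\sim N(0,I_p),\qquad\epsilon_i\sim P,
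\end{equation}
where $x_i$ and $\epsilon_i$ are independent. The vector $\betastar$ lies in $\Theta=\{\beta:\|\beta\|_0\le k,\ \|\beta\|\le R\}$, for an arbitrary fixed $R>0$. Unless stated otherwise, there are constants $a<1$ and $c\in(0,\infty)$ such that
\begin{equation}
\label{EqnScaling}
\log\log p=o(\log k),\qquad k\le p^a,\qquad\frac{2k\log(p/k)}{n}\to c.
\end{equation}
An algorithm is \emph{fast} if it runs in time $\exp(k^{1-\delta})$ for some $\delta>0$. Under this scaling, every polynomial-time algorithm is fast.

\subsection{Smoothed Fisher information}

The Fisher information of a law $F$ on $\real$ is
\begin{equation}
\label{EqnFisher}
I(F)=\sup_{\psi}\frac{(\int\psi'\,dF)^2}{\int\psi^2\,dF},
\end{equation}
where $\psi$ ranges over compactly supported $C^1$ functions with $\int\psi^2dF>0$. It is finite exactly when $F$ has an absolutely continuous density $f$ with $\int(f')^2/f<\infty$, and then it equals this integral~\cite[Theorem 4.2]{HubRon09}. Write $I_r=I(P*N(0,r^2))$. This quantity is nonincreasing in $r\ge0$, and it is continuous, finite, and positive for $r>0$.

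Fix $r>0$, let $\zeta\sim N(0,1)$ be independent of $\epsilon\sim P$, and define
\begin{equation}
\label{EqnScalar}
y=r\zeta+\epsilon,\qquad m(y)=\E[\zeta\mid y],\qquad t=\zeta-m(y).
\end{equation}
If $f_r$ is the density of $y$, then $m=-rf_r'/f_r$. Hence
\[
J(r):=r^2I_r=\E[m(y)^2]\in(0,1],\qquad\E[t\mid y]=0,\qquad\E[t^2]=1-J(r).
\]
By Jensen's inequality, the $L^q$ norms of $m(y)$ and $t$ are at most one and two times that of $\zeta$, respectively. With the convention $\sup\emptyset=0$, put
\[
r_-=\sup\{r\in(0,R]:J(r)<c\},\qquad r_+=\sup\{r\in(0,R]:J(r)\le c\}.
\]
Since $r_-(c)\le r_+(c)\le r_-(c')$ whenever $c<c'$, the two radii agree for all but countably many $c$. We denote their common value by $r_*$.

\subsection{The hidden direction model}

The problem from which we reduce is regression with the conditional mean of the covariates removed. Its observations are i.i.d.\ pairs $(x,y)\in\real^N\times\real$, drawn from one of two laws:
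\begin{itemize}
\item Under $\bP$, a uniformly random set $S\subseteq\{1,\dots,N\}$ of size $k$ is drawn once. For each observation, $(t,y)$ is drawn as in~\eqref{EqnScalar}, and
\begin{equation}
\label{EqnHidden}
x=g-\inprod{g}{e_S}e_S+te_S,
\end{equation}
where $g\sim N(0,I_N)$ is independent of $(t,y)$.
\item Under $\bQ$, the response $y$ has the same marginal law, and $x\sim N(0,I_N)$ is independent of $y$.
\end{itemize}
This is a sparse instance of non-Gaussian component analysis~\cite{DiaEtal17}. Under $\bP$ we have $\E[x\mid y,S]=0$, so correlating $x$ with a function of $y$ gives no first-order signal. If $P=N(0,\sigma^2)$, then $x$ is independent of $y$, and given $S$ it has law $N(0,I_N-\theta e_Se_S^T)$ with $\theta=r^2/(r^2+\sigma^2)$.

\subsection{Hardness assumptions}

Call a sequence of dimensions $(n,N,k)$ with $N\to\infty$ \emph{admissible} if $\log\log N=o(\log k)$, $k\le N^{1-\delta}$ for some $\delta>0$, and $k\le n=O(k\log N)$. Along such a sequence, $n$ is polynomially smaller than both $k^2$ and $N$.

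\begin{assumption}[Hidden direction]
\label{AsHidden}
For every $r>0$ and every admissible sequence, no fast test based on $n$ observations satisfies both $\bP(\mathrm{accept})=\Omega(1)$ and $\bQ(\mathrm{accept})\le e^{-\Omega(n)}$.
\end{assumption}

Assumption~\ref{AsHidden} is a statement about a fixed law $P$, and we propose it when $P$ has a bounded density. Some restriction is needed, since lattice methods can exploit exactly noiseless observations~\cite{GamZad18}. For Gaussian errors, we will need only the following statement. Let $q=k/N$, and let $v_S=(\mathbf{1}_S-q\mathbf{1})/\sqrt{k(1-q)}$ be the centered and normalized indicator of $S$.

\begin{assumption}[Negative spike]
\label{AsWishart}
For every $\theta\in(0,1)$ and every admissible sequence, no fast test distinguishes, with advantage $\Omega(1)$, between $n$ samples from $N(0,I_N)$ and $n$ samples from $N(0,I_N-\theta v_Sv_S^T)$, where $S$ is uniformly random.
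\end{assumption}

This is the spiked Wishart conjecture of~\cite{BanEtal20}, with the running time $\exp((k^2/n)^{1-o(1)})$ predicted for sparse spikes in~\cite{DinEtal21,DinEtal24}. Those papers use centered i.i.d.\ or sparse Rademacher priors. We verify the corresponding low-degree bound for our centered prior in Proposition~\ref{PropLowDegree}.

\section{Main results}
\label{SecMain}

\subsection{The optimal error}

\begin{theorem}
\label{ThmMain}
Suppose the scaling~\eqref{EqnScaling} holds.
\begin{itemize}
\item[(a)] For every law $P$ and every $\rho>r_+$, there is a polynomial-time estimator such that
\[
\inf_{\betastar\in\Theta}\mprob\big(\|\betahat-\betastar\|\le\rho\big)\to1.
\]
\item[(b)] Suppose Assumption~\ref{AsHidden} holds for $P$, or suppose $P$ is a nondegenerate Gaussian law and Assumption~\ref{AsWishart} holds. Then for every $\rho<r_-$, every fast estimator satisfies
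\[
\inf_{\betastar\in\Theta}\mprob\big(\|\betahat-\betastar\|\le\rho\big)\to0.
\]
\end{itemize}
\end{theorem}

\paragraph{Remark:}
The lower bound allows the estimator to know $P$, to return a dense vector, and to run in nearly exponential time. It holds on average over the signals $re_S$, for any $r\in(\rho,R]$ with $J(r)<c$. When $k=p^{o(1)}$, our reductions run in polynomial time, so the polynomial-time form of either assumption already rules out polynomial-time estimators.

\subsection{Reduction from the hidden direction model}

Part (b) rests on the following unconditional result, proved in Appendix~\ref{AppReduction}.

\begin{theorem}
\label{ThmReduction}
Suppose $k\to\infty$, $k\le p^a$ for some $a<1$, and $2kL/n\to c$. Fix $P$ and $r>0$ with $J(r)<c$. Choose $\alpha>0$ such that $J(r)/c+2\sqrt{\alpha}+\alpha<1$, and set
\[
N=\lfloor k(p/k)^\alpha\rfloor,\qquad k_0=\lfloor k(p/k)^{-\alpha/2}\rfloor.
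\]
Suppose an estimator with running time $\mathsf{T}$ satisfies $\mprob(\|\betahat-\betastar\|\le\rho)\ge\pi_0$ when $\betastar=re_S$ for a uniformly random $S\subseteq\{1,\dots,p\}$ of size $k$, where $\rho<r$ and $\pi_0>0$ are constants. Then there is a test for the hidden direction model in dimension $N$ that uses $2n$ observations, runs in time $(N+1)^{k_0}(\mathsf{T}+p^{O(1)})$, and satisfies
\[
\bP(\mathrm{accept})\ge\pi_0-o(1),\qquad\bQ(\mathrm{accept})\le e^{-\Omega(n)}.
\]
\end{theorem}

\paragraph{Remark:}
The idea is short. A hidden direction sample would become a regression sample if we could add the vector $h=(m(y_i))_{i\le n}/\sqrt{k}$ to the $k$ columns in $S$. As $S$ is unknown, we add $h$ to all $N$ columns. The irrelevant columns now have law $N(h,I_n)$, which is wrong. However, among $p$ standard Gaussian columns, about $pe^{-\|h\|^2/2}$ look as if they had been drawn from $N(h,I_n)$. We generate such columns and swap ours for some of these look-alikes, which leaves the distribution unchanged. There are enough look-alikes as long as $\|h\|^2/2\approx nJ(r)/(2k)$ stays below $\log(p/k)$, which is condition~\eqref{EqnThreshold}.

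\subsection{Establishing the hardness assumption}

We first relate the two assumptions. The spike $e_S$ has a nonzero mean, while $v_S$ does not. The difference carries only $O(nk/N+1)$ nats of information, and so it can be guessed.

\begin{proposition}
\label{PropGaussian}
Assumption~\ref{AsWishart} implies Assumption~\ref{AsHidden} for $P=N(0,\sigma^2)$, for every $\sigma>0$.
\end{proposition}

Next, let $\Adv_D$ be the supremum of $\E_\bP[f]/(\E_\bQ[f^2])^{1/2}$ over polynomials $f$ of degree at most $D$ in $x_1,\dots,x_n$, whose coefficients are arbitrary square-integrable functions of $y_1,\dots,y_n$. Degree $D$ is the usual proxy for running time $e^{D}$, up to logarithmic factors in the exponent~\cite{KunEtal19}.

\begin{proposition}
\label{PropLowDegree}
Suppose $n\ge k$ and $1\le D\le k^2/(36^2n)$.
\begin{itemize}
\item[(a)] For every $P$ and $r$, the hidden direction model satisfies $\Adv_D^2\le\exp(2k^2/N)$.
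\item[(b)] If $n=o(N)$ and $D=o(k^2/n)$, the model in Assumption~\ref{AsWishart} satisfies $\Adv_D\to1$.
\end{itemize}
\end{proposition}

\paragraph{Remark:}
Along an admissible sequence, we may take $D=k^{1-o(1)}$. The bound in (a) is then $e^{o(D)}$, and it tends to one if $k^2=o(N)$. By contrast, the indicator of a test violating Assumption~\ref{AsHidden} would achieve the ratio $e^{\Omega(n)}$. Both propositions are proved in Appendix~\ref{AppProps}.

\section{Optimization}
\label{SecOpt}

We now describe the estimator in Theorem~\ref{ThmMain}(a). If the current iterate has error $s$, its residuals behave like draws from $P*N(0,s^2)$. The best loss for the next step is the negative log density of this law, which is generally nonconvex and changes with $s$. We estimate its derivative from the variational formula~\eqref{EqnFisher}.

Let $\psi_1,\psi_2,\dots$ be a fixed enumeration of the compactly supported $C^2$ cubic splines with rational knots and coefficients. They are dense among compactly supported $C^1$ functions in the norm $\|\psi\|_\infty+\|\psi'\|_\infty$. The algorithm has two integer parameters, $M$ and $T$.

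\paragraph{Procedure:} Start from $\beta^0=0$ and apply the following update $\beta\mapsto\beta^+$ a total of $T$ times.
\begin{itemize}
\item[(1)] For $j\le M$, compute
\[
\ahat_j=\frac1n\sum_{i=1}^n\psi_j'(y_i-x_i^T\beta),\qquad\bhat_j=\frac1n\sum_{i=1}^n\psi_j(y_i-x_i^T\beta)^2.
\]
Choose $j$ to maximize $\ahat_j^2/(\bhat_j+1/M)$. If $\ahat_j=0$, set $\beta^+=\beta$.
\item[(2)] Otherwise, set
\[
u=\beta+\frac{1}{n\ahat_j}\sum_{i=1}^n\psi_j(y_i-x_i^T\beta)x_i,\qquad\lambda=\frac{1}{|\ahat_j|}\sqrt{\frac{2L\bhat_j}{n}},\qquad\beta^+=\mathcal{H}_k(\Soft_\lambda(u)).
\]
\end{itemize}

\begin{theorem}
\label{ThmAlgorithm}
Suppose $p/k\to\infty$ and $2kL/n\to c\in(0,\infty)$. Let $P$ be arbitrary and let $r_+<\rho\le R$. There are constants $M_0$ and $T_0$, depending only on $(P,c,R,\rho)$, such that for all fixed $M\ge M_0$ and $T\ge T_0$, the final iterate $\betahat$ satisfies
\[
\inf_{\betastar\in\Theta}\mprob\big(\|\betahat-\betastar\|\le\rho\big)\to1.
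\]
\end{theorem}

\paragraph{Remark:}
Every step reuses the whole sample, as sample splitting would spoil the constant. Reuse is harmless because the iterates stay close to a fixed $k$-dimensional subspace, and $k=o(n)$. The proof is in Appendix~\ref{AppAlgorithm}.

\section{Examples}
\label{SecExamples}

The lower bounds in this section are conditional, as in Theorem~\ref{ThmMain}(b).

\paragraph{Gaussian errors:}
Here $J(r)=r^2/(r^2+\sigma^2)$. For $c<1$ and large $R$, the optimal squared error is
\[
r_*^2=\frac{\sigma^2c}{1-c}\sim\sigma^2\,\frac{2k\log(p/k)}{n-2k\log(p/k)}.
\]
This is the sparse limit of the Lasso's worst-case risk computed in~\cite{DonEtal11}, so no tractable nonconvex penalty can improve on that formula in the worst case. For signals $re_S$, no fast estimator achieves error $\rho<r$ when
\[
n\le(2-\delta)\left(1+\frac{\sigma^2}{r^2}\right)k\log(p/k).
\]
For large $r/\sigma$, this is far above the information-theoretic threshold $2k\log(p/k)/\log(1+r^2/\sigma^2)$ established in~\cite{ReeEtal19} for $k\le p^{1/2-\delta}$.

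\paragraph{A universal sample size:}
If $P$ is not a point mass, then $\zeta$ is not determined by $y$, so $J(r)<1$ for all $r$. Hence $r_*=R$ whenever $c\ge1$. With at most $2k\log(p/k)$ observations, no fast estimator has a better worst-case guarantee than the zero vector.

\paragraph{Heavy tails and efficiency:}
Suppose $I(P)<\infty$. Then $I_r\uparrow I(P)$ as $r\downarrow0$, so $r_\pm^2\sim c/I(P)$ as $c\to0$. The optimal squared error thus approaches $2k\log(p/k)/(nI(P))$, with no condition on the smallest coefficient. For Cauchy errors of scale $\sigma$, this equals $4\sigma^2k\log(p/k)/n$.

\section{Discussion}

Under the stated assumptions, one function of the error law determines both the sample size and the accuracy available to tractable sparse regression. The reduction uses only the joint law of $(\zeta,y)$, so it also applies to other single-index models, with $J=\E[(\E[\zeta\mid y])^2]$.

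Several questions remain. We do not know whether Assumption~\ref{AsWishart} follows from the planted clique conjecture, whose known reductions give only weak negative spikes~\cite{BreBre20}. Nor do we know whether it implies Assumption~\ref{AsHidden} for non-Gaussian errors. Finally, our exact constants rely on Gaussian covariates, and they do not address outliers in the design.

\appendix

\section{Proofs of main theorems}

\subsection{Proof of Theorem~\ref{ThmReduction}}
\label{AppReduction}

Write $J=J(r)$. Let $z_1,\dots,z_N\in\real^n$ be the columns formed by the covariates of the first $n$ observations, and let $y\in\real^n$ collect their responses. Define
\[
h=\frac{(m(y_i))_{i\le n}}{\sqrt{k}},\qquad\tau=1+\sqrt{2\alpha L},\qquad B=\exp\left(\frac{\|h\|^2}{2}+\tau\|h\|\right).
\]
Call $w\in\real^n$ \emph{low} if $\inprod{h}{w-h}\le\tau\|h\|$. Put $w_b=z_b+h$ and $H=\{b:w_b\text{ is not low}\}$. The test is as follows:
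\begin{itemize}
\item[(i)] Draw $p-k$ fresh $N(0,I_n)$ vectors. Mark each such vector $w$ independently with probability
\[
B^{-1}\exp\big(\inprod{h}{w}-\|h\|^2/2\big)\,1\{w\text{ is low}\},
\]
which is at most one.
\item[(ii)] For each $K\subseteq H$ with $|K|\le k_0$, let $U=H^c\cup K$ and $d=|U|-k$. Skip $K$ if $d<0$ or if fewer than $d$ vectors are marked. Otherwise, delete the first $d$ marked vectors, add the vectors $(w_b)_{b\in U}$, and arrange the resulting $p$ columns in uniformly random order to form $X$. Run the estimator on $(X,y)$. Let $u_K\in\real^N$ hold the estimated coefficient of $w_b$ in position $b\in U$, and zero elsewhere. Normalize $u_K$ to unit length, skipping $K$ if $u_K=0$.
\item[(iii)] Let $\gamma=J(1-\rho^2/r^2)/2$. Accept if some $u_K$ satisfies $\frac1n\sum_{i=n+1}^{2n}\inprod{x_i}{u_K}^2\le1-\gamma$.
\end{itemize}
There are at most $(N+1)^{k_0}$ sets $K$, which gives the running time.

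Under $\bQ$, the vectors $u_K$ are independent of the second half of the sample. The lower tail bound for $\chi^2_n$ gives
\[
\bQ(\mathrm{accept})\le(N+1)^{k_0}e^{-n\gamma^2/4}.
\]
Since $\log p\le L/(1-a)$, we have $k_0\log(N+1)=O(kLe^{-\alpha L/2})=o(n)$. This proves the bound under $\bQ$. We now work under $\bP$.

\paragraph{Step 1: The correct set is examined.}
The variables $m(y_i)$ and $t_i$ have bounded moments, and $\E[m(y_i)t_i]=0$. Chebyshev's inequality therefore gives
\begin{equation}
\label{EqnH}
\|h\|^2=\frac{nJ}{k}(1+o_P(1))=\frac{2LJ}{c}(1+o_P(1)),\qquad\frac{\inprod{h}{t}}{\|h\|}=O_P(1),
\end{equation}
where $t=(t_i)_{i\le n}$. For $b\in S$, equation~\eqref{EqnHidden} reads $z_b=g_b-\bar g+t/\sqrt{k}$. Here the $g_b$ are i.i.d.\ $N(0,I_n)$ vectors independent of $(t,y)$, and $\bar g$ is their average over $S$. Given $(t,y)$, the variable $\inprod{h}{z_b}/\|h\|$ is thus Gaussian with variance at most one and mean $\inprod{h}{t}/(\|h\|\sqrt{k})$. By~\eqref{EqnH}, this mean is at most one with probability tending to one. On that event, each $b\in S$ belongs to $H$ with conditional probability at most $e^{-(\tau-1)^2/2}=e^{-\alpha L}$. By Markov's inequality, $K^*=H\cap S$ satisfies $|K^*|\le k_0$ with probability tending to one.

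\paragraph{Step 2: Enough vectors are marked.}
Given $y$, each fresh vector is marked with probability $\Phi(\tau)/B\ge1/(2B)$, where $\Phi$ is the standard normal distribution function. By~\eqref{EqnH},
\[
\log B=L\left(\frac{J}{c}+2\sqrt{\frac{\alpha J}{c}}+o_P(1)\right).
\]
We also have $p-k\sim ke^L$ and $N\le ke^{\alpha L}$. By the choice of $\alpha$, the ratio $(p-k)/(BN)$ tends to infinity in probability. Hence at least $N$ vectors are marked, with probability tending to one.

\paragraph{Step 3: The resulting data follow the regression model.}
For $b\in S$, we have $w_b=g_b-\bar g+\zeta/\sqrt{k}$, where $\zeta=(\zeta_i)_{i\le n}\sim N(0,I_n)$ is independent of the $g_b$. Thus $(w_b)_{b\in S}$ are i.i.d.\ $N(0,I_n)$ vectors, independent of the errors, and
\[
y=r\zeta+\epsilon=\frac{r}{\sqrt{k}}\sum_{b\in S}w_b+\epsilon.
\]
Now condition on $S$, $y$, $(w_b)_{b\in S}$, and $H$. For $K=K^*$, we have $S\subseteq U$, and the $d$ vectors $(w_b)_{b\in U\setminus S}$ are i.i.d.\ from the law $N(h,I_n)$ conditioned on being low. Given the marks, the marked fresh vectors are i.i.d.\ from this same law, because their density is proportional to the standard Gaussian density times the marking probability.

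Consider the operation that replaces the first $d$ marked vectors by $(w_b)_{b\in U\setminus S}$ if at least $d$ are marked, and does nothing otherwise. It preserves the conditional law of the $p-k$ fresh vectors. After the operation, they are therefore i.i.d.\ $N(0,I_n)$ and independent of $(y,(w_b)_{b\in S})$. Adding $(w_b)_{b\in S}$ and permuting at random gives an exact sample from model~\eqref{EqnModel}, with $\betastar$ distributed as in the theorem. On the events of Steps 1 and 2, this is the sample that the test constructs for $K^*$.

\paragraph{Step 4: The test accepts.}
With probability at least $\pi_0-o(1)$, the run for $K^*$ returns $\betahat$ with $\|\betahat-\betastar\|\le\rho$. The squared cosine of the angle between $\betahat$ and $\betastar$ is then at least $1-\rho^2/r^2$. Deleting coordinates outside the support of $\betastar$ cannot decrease it, so $\inprod{u_{K^*}}{e_S}^2\ge1-\rho^2/r^2$. For an observation in the second half, equation~\eqref{EqnHidden} gives
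\[
\E\big[\inprod{x_i}{u_{K^*}}^2\mid S,u_{K^*}\big]=1-J\inprod{u_{K^*}}{e_S}^2\le1-2\gamma.
\]
The conditional fourth moment is bounded by a universal constant. By Chebyshev's inequality, the test accepts with conditional probability $1-o(1)$. \qed

\subsection{Proof of Theorem~\ref{ThmAlgorithm}}
\label{AppAlgorithm}

For $Z\sim N(0,1)$ independent of $\epsilon\sim P$, define
\[
a_j(s)=\E[\psi_j'(\epsilon+sZ)],\qquad b_j(s)=\E[\psi_j(\epsilon+sZ)^2],\qquad I^{(M)}(s)=\max_{j\le M}\frac{a_j(s)^2}{b_j(s)+1/M}.
\]
The functions $a_j$ and $b_j$ are Lipschitz. Since $\rho>r_+$, we have $J>c$ on $[\rho,R]$. By continuity, there is $\delta\in(0,1)$ such that $J\ge c/(1-\delta)^3$ on this interval.

The continuous functions $I^{(M)}$ increase with $M$. By~\eqref{EqnFisher} and the density of the $\psi_j$, their limit at $s$ is at least $I_s\ge I_{s\vee\rho}$. The relatively open sets $\{s\in[0,R]:I^{(M)}(s)>(1-\delta)I_{s\vee\rho}\}$ therefore increase and cover $[0,R]$. By compactness, there is $M_0$ such that
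\begin{equation}
\label{EqnEfficacy}
I^{(M)}(s)\ge(1-\delta)I_{s\vee\rho}\ge\frac{c}{(1-\delta)^2(s\vee\rho)^2},\qquad\forall s\in[0,R],\ M\ge M_0.
\end{equation}
Fix such an $M$, and fix a set $S$ of size $k$ containing the support of $\betastar$. For a vector $\beta$, write
\[
s=\|\beta_S-\betastar_S\|,\qquad\omega=\|\beta_{S^c}\|,\qquad G^j=\frac1n\sum_{i=1}^n\psi_j(y_i-x_i^T\beta)x_i,\qquad\gamma_j=\sqrt{2L\bhat_j/n}.
\]
The following lemma is proved in Appendix~\ref{AppLemma}.

\begin{lemma}
\label{LemUniform}
There is a constant $C$ such that the following holds with probability tending to one, uniformly in $\betastar\in\Theta$. For all $k$-sparse $\beta$ with $s\le R$, all $j\le M$, and all $A\subseteq S^c$ with $|A|\le k$, each of the quantities
\[
|\ahat_j-a_j(s)|,\qquad|\bhat_j-b_j(s)|,\qquad\|G^j_S-a_j(s)(\betastar-\beta)_S\|,\qquad\|\Soft_{\gamma_j}(G^j_A)\|
\]
is at most $C(\omega+L^{-1/4})$.
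\end{lemma}

We work on this event, where all the $o(1)$ terms below are deterministic. Suppose the current iterate is $k$-sparse with $s\le R$ and $\omega=o(1)$, as is true for $\beta^0$. By the lemma, the selected index $j$ satisfies
\[
\frac{\ahat_j^2}{\bhat_j+1/M}=I^{(M)}(s)+o(1).
\]
Together with~\eqref{EqnEfficacy}, this shows that $|\ahat_j|$ is bounded away from zero, and that
\begin{equation}
\label{EqnLambda}
k\lambda^2=\frac{2kL}{n}\cdot\frac{\bhat_j}{\ahat_j^2}\le(1-\delta)^2(s\vee\rho)^2+o(1).
\end{equation}
The lemma also gives
\[
\|u_S-\betastar_S\|=\frac{\|G^j_S-\ahat_j(\betastar-\beta)_S\|}{|\ahat_j|}=o(1),\qquad\|\Soft_\lambda(u_A)\|\le\omega+\frac{\|\Soft_{\gamma_j}(G^j_A)\|}{|\ahat_j|}=o(1),
\]
for all $A\subseteq S^c$ with $|A|\le k$, since soft thresholding is $1$-Lipschitz.

Let $\bar\beta=\Soft_\lambda(\betastar)$, and let $W$ be the union of $S$ and the support of $\beta^+$. The last display implies $\|(\Soft_\lambda(u)-\bar\beta)_W\|=o(1)$. On $W$, the vector $\beta^+$ is a best $k$-sparse approximation of $\Soft_\lambda(u)$, and $\bar\beta$ is $k$-sparse. Hence
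\[
\|\beta^+-\bar\beta\|\le2\|(\Soft_\lambda(u)-\bar\beta)_W\|=o(1).
\]
Moreover, $\bar\beta$ is supported on $S$ and $\|\bar\beta-\betastar\|\le\sqrt{k}\lambda$. By~\eqref{EqnLambda}, the new iterate satisfies
\[
\omega^+=o(1),\qquad s^+\le(1-\delta)(s\vee\rho)+o(1).
\]
In particular, $s^+\le R$ for large $p$, so the argument can be repeated. After any fixed number $T$ of steps,
\[
\|\betahat-\betastar\|\le\max\{(1-\delta)^TR,\ (1-\delta)\rho\}+o(1).
\]
It remains to choose $T_0$ with $(1-\delta)^{T_0}R<\rho$. \qed

\subsection{Proof of Theorem~\ref{ThmMain}}

Part (a) follows from Theorem~\ref{ThmAlgorithm} if $\rho\le R$. If $\rho>R$, the zero estimator suffices.

For part (b), Proposition~\ref{PropGaussian} allows us to suppose that Assumption~\ref{AsHidden} holds, since shifting $P$ by a constant changes nothing. Choose $r\in(\rho,R]$ with $J(r)<c$. Suppose a fast estimator succeeds with probability at least $\pi_0>0$ on average over $\betastar=re_S$, along a subsequence. Apply Theorem~\ref{ThmReduction}. We have $\log N\asymp\log p$ and $N/k\succsim p^{\alpha(1-a)}$, so $(2n,N,k)$ is admissible. Furthermore,
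\[
k_0\log(N+1)\le k^{1-\alpha(1-a)/2+o(1)},
\]
so the resulting test is fast. This contradicts Assumption~\ref{AsHidden}. If $k=p^{o(1)}$, then $k_0=0$ for large $p$, and the reduction takes polynomial time. \qed

\section{Proofs of propositions in Section~\ref{SecMain}}
\label{AppProps}

\subsection{Proof of Proposition~\ref{PropGaussian}}

Suppose a fast test $\varphi$ accepts with probability at least $\pi_0>0$ under $\bP$ and at most $e^{-\Omega(n)}$ under $\bQ$. Under both laws, the responses are independent of the covariate matrix $X\in\real^{n\times N}$, so we may regard them as internal randomness of $\varphi$. Under $\bP$, given $S$, the rows of $X$ have covariance $I_N-\theta e_Se_S^T$, where $\theta=r^2/(r^2+\sigma^2)$.

Let $u=\mathbf{1}/\sqrt{N}$, so that $e_S=\sqrt{q}\,u+\sqrt{1-q}\,v_S$ and $u\perp v_S$. Put $w=Xu$, and let $O_w$ be an orthogonal matrix with first row $w^T/\|w\|$, chosen as a function of $w$. Let $\xi$ be the first row of $O_wX(I-uu^T)$, and let $Z$ consist of the other $n-1$ rows. The triple $(w,\xi,Z)$ determines $X$.

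Under $\bQ$, its three parts are independent and standard Gaussian, with $\xi$ and the rows of $Z$ lying in $u^\perp$. Under $\bP$, given $S$, Gaussian conditioning shows that
\[
w\sim N(0,(1-\theta q)I_n),\qquad\xi\mid w\sim N(-b\|w\|v_S,\Sigma),
\]
and that $Z$ is independent of $(w,\xi)$ with i.i.d.\ $N(0,\Sigma)$ rows. Here
\[
b=\frac{\theta\sqrt{q(1-q)}}{1-\theta q},\qquad\Sigma=I_N-uu^T-\theta'v_Sv_S^T,\qquad\theta'=\frac{\theta(1-q)}{1-\theta q}\le\theta.
\]
We can produce $Z$ from a sample of the problem in Assumption~\ref{AsWishart}, with the correct law under each hypothesis. To do so, replace each row $x$ by $\sqrt{\theta'/\theta}\,x+\sqrt{1-\theta'/\theta}\,g$, with $g$ a fresh standard Gaussian vector, and project onto $u^\perp$.

Let $\Lambda$ be the likelihood ratio of $(w,\xi)$ under $\bP$ given $S$, relative to $\bQ$. With $\kappa(x)=(x-1-\log x)/2$, we have
\[
\E_\bP[\log\Lambda]=n\kappa(1-\theta q)+\frac{b^2n(1-\theta q)}{2}+\kappa(1-\theta')=O(nq+1).
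\]
The negative part of $\log\Lambda$ has $\bP$-expectation at most one. By Markov's inequality, there is $\Delta=O(nq+1)$ such that $\bP(\log\Lambda>\Delta)\le\pi_0/2$.

Given $Z$, our new test draws $\lceil e^\Delta\rceil$ independent copies of $(w,\xi)$ from $\bQ$, runs $\varphi$ on each resulting matrix, and accepts if any run accepts. Let $A(Z)$ be the conditional probability that one run accepts. A change of measure gives
\[
\bP(\varphi\text{ accepts},\ \log\Lambda\le\Delta\mid S,Z)\le\min\{1,e^\Delta A(Z)\}.
\]
Hence $\E_\bP[\min\{1,e^\Delta A(Z)\}]\ge\pi_0/2$. Since $1-e^{-x}\ge\frac12\min\{1,x\}$ for $x\ge0$, the new test accepts the spiked sample with probability at least $\pi_0/4$.

Under the null, every run sees a sample from $\bQ$, so the acceptance probability is at most $\lceil e^\Delta\rceil e^{-\Omega(n)}\to0$. Finally, admissibility gives $nq\le k^{1-\delta}$ for some $\delta>0$, so the new test is fast. This contradicts Assumption~\ref{AsWishart}. If $k=N^{o(1)}$, then $nq\to0$, and only a bounded number of runs is needed. \qed

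\subsection{Proof of Proposition~\ref{PropLowDegree}}

Let $e$ denote the hidden unit vector, which is $e_S$ in part (a) and $v_S$ in part (b). Let $h_j$ be the orthonormal Hermite polynomials, and let $h_\nu(x)=\prod_bh_{\nu_b}(x_b)$ for a multi-index $\nu$. Comparing generating functions in~\eqref{EqnHidden} gives
\[
\E[h_\nu(x)\mid y,e]=\E[h_{|\nu|}(t)\mid y]\,\sqrt{|\nu|!/\nu!}\;e^\nu.
\]
Under $\bQ$, products of these polynomials are orthonormal given the responses. By Parseval's identity and the multinomial theorem, $\Adv_D^2$ is the expectation of the terms of degree at most $D$ in the formal power series $(\sum_j\lambda_jx^j)^n$, evaluated at $x=\inprod{e}{e'}$. Here $e'$ is an independent copy of $e$, and $\lambda_j=\E[(\E[h_j(t)\mid y])^2]$.

We have $\lambda_0=1$ and $\lambda_1=0$. For an independent $W\sim N(0,1)$, the identity $\sqrt{j!}\,h_j(t)=\E_W[(t+iW)^j]$ yields
\[
\lambda_j\le\frac{\E[(|t|+|W|)^{2j}]}{j!}\le\frac{9^j\,\E[W^{2j}]}{j!}\le18^j.
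\]
Hence $\Adv_D^2\le\E[F_D(18|\inprod{e}{e'}|)]$, where $F_D$ is the truncation of $(1+\sum_{j\ge2}x^j)^n$ at degree $D$.

Let $x_0=\sqrt{D/n}\le1/2$. For $0\le x\le x_0$, we have $F_D(x)\le e^{2nx^2}$. For $x\ge x_0$, we have $F_D(x)\le(x/x_0)^De^{2D}\le e^{2Dx/x_0}$. Thus
\begin{equation}
\label{EqnFD}
F_D(x)\le\exp\big(2\min\{nx^2,\ \sqrt{nD}\,x\}\big),\qquad\forall x\ge0.
\end{equation}
The overlap $\ell=|S\cap S'|$ is hypergeometric, so its moment generating function is bounded by that of a $\mathrm{Binomial}(k,q)$ variable~\cite{Hoe63}.

In part (a), $\inprod{e}{e'}=\ell/k$. Since $36\sqrt{nD}\le k$, inequality~\eqref{EqnFD} gives
\[
\Adv_D^2\le\E[\exp(\ell)]\le\exp(2kq)=\exp(2k^2/N).
\]
In part (b), $\inprod{e}{e'}=(\ell-kq)/(k(1-q))$ and $q\to0$. Put $V=\min\{(\ell-kq)^2/(kq),\ |\ell-kq|\}$. Since $n/k^2=(n/N)/(kq)$ and $\sqrt{nD}=o(k)$, the exponent in~\eqref{EqnFD} is at most $o(1)\cdot V$. Bernstein's inequality gives $\mprob(V\ge x)\le2e^{-x/3}$, so $\Adv_D^2\le\E[e^{o(1)V}]\to1$. The constant polynomial shows that $\Adv_D\ge1$. \qed

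\section{Proof of Lemma~\ref{LemUniform}}
\label{AppLemma}

Constants may depend on $M$, $R$, and $c$. The functions $\psi_j$ and $\psi_j'$ are bounded and Lipschitz. The Gaussian operator norm bound and a union bound over supports show that, with probability tending to one,
\begin{equation}
\label{EqnSparseNorm}
\|Xv\|\le C\sqrt{n}\,\|v\|\qquad\text{for all $2k$-sparse $v$},
\end{equation}
because $n\asymp kL$.

Let $\mathcal{N}$ be a $(1/L)$-net of the ball of radius $R$ around $\betastar$ in $\real^S$, with $\log|\mathcal{N}|=O(k\log L)$. For $\beta$ as in the lemma, choose $\beta'\in\mathcal{N}$ with $\|\beta-\beta'\|\le\omega+1/L$. The difference is $2k$-sparse. By~\eqref{EqnSparseNorm}, replacing $\beta$ by $\beta'$ changes each of $\ahat_j$, $\bhat_j$, $\bhat_j^{1/2}$, $G^j_S$, and $G^j_A$ by at most $C\|\beta-\beta'\|$. It changes $\sqrt{k}\gamma_j=(2kL\bhat_j/n)^{1/2}$ and the population terms by at most the same order. It therefore suffices to prove the bound $CL^{-1/4}$ for all points of $\mathcal{N}$.

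Fix $\beta\in\mathcal{N}$ and $j\le M$. The residuals are i.i.d.\ with law $P*N(0,s^2)$, so $\E[\ahat_j]=a_j(s)$ and $\E[\bhat_j]=b_j(s)$. Stein's identity gives $\E[G^j_S]=a_j(s)(\betastar-\beta)_S$. The summands of $\ahat_j$ and $\bhat_j$ are bounded, and those of $\inprod{G^j_S}{v}$ are sub-Gaussian with bounded parameter for each unit vector $v\in\real^S$. Using a $\frac12$-net of such vectors, we find that the first three quantities in the lemma are at most $L^{-1/4}$, except with probability at most
\[
C\,5^k\exp(-c'nL^{-1/2})\le\exp(-c''k\sqrt{L}),
\]
for large $p$.

For the last quantity, condition on $X_S$ and the errors, which determine the residuals. Then $G^j_{S^c}=(\bhat_j/n)^{1/2}Z$ with $Z\sim N(0,I_{p-k})$, so
\[
\|\Soft_{\gamma_j}(G^j_A)\|\le(\bhat_j/n)^{1/2}\,\|\Soft_{\sqrt{2L}}(Z)\|.
\]
Since $\E[(|Z_1|-x)_+^2]\le e^{-x^2/2}$ for $x\ge0$, we have $\E\|\Soft_{\sqrt{2L}}(Z)\|^2\le pe^{-L}=k$. The map $Z\mapsto\|\Soft_{\sqrt{2L}}(Z)\|$ is $1$-Lipschitz. By Gaussian concentration, it is at most $\sqrt{k}(1+L^{1/4})$, except with probability $\exp(-k\sqrt{L}/2)$. As $k/n=O(1/L)$, the last quantity is $O(L^{-1/4})$ for all $A$ simultaneously.

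A union bound over $\mathcal{N}$ and $j\le M$ completes the proof, since $\log L=o(\sqrt{L})$. \qed

\begin{thebibliography}{99}
\small
\bibitem{ArpVen23} G. Arpino and R. Venkataramanan. Statistical-computational tradeoffs in mixed sparse linear regression. \emph{COLT}, 2023.
\bibitem{BanEtal22} A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein, and I. Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{NeurIPS}, 2022.
\bibitem{BanEtal20} A. Bandeira, D. Kunisky, and A. Wein. Computational hardness of certifying bounds on constrained PCA problems. \emph{ITCS}, 2020.
\bibitem{BreBre20} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.
\bibitem{BuhEtal24} R.-D. Buhai, J. Ding, and S. Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. \emph{COLT}, 2024.
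\bibitem{ComSch26} S. Compton and T. Schramm. Algorithms for adaptive and heteroskedastic linear regression at the computational threshold. arXiv:2608.18402, 2026.
\bibitem{DiaEtal25} I. Diakonikolas, C. Gao, D. Kane, J. Lafferty, and A. Pensia. Information-computation tradeoffs for noiseless linear regression with oblivious contamination. arXiv:2510.10665, 2025.
\bibitem{DiaEtal17} I. Diakonikolas, D. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.
\bibitem{DinEtal25} J. Ding, Y. Hua, L. Slot, and D. Steurer. Low degree conjecture implies sharp computational thresholds in stochastic block model. Preprint, 2025.
\bibitem{DinEtal21} Y. Ding, D. Kunisky, A. Wein, and A. Bandeira. The average-case time complexity of certifying the restricted isometry property. \emph{IEEE Trans. Inform. Theory}, 67, 2021.
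\bibitem{DinEtal24} Y. Ding, D. Kunisky, A. Wein, and A. Bandeira. Subexponential-time algorithms for sparse PCA. \emph{Found. Comput. Math.}, 24, 2024.
\bibitem{DonEtal11} D. Donoho, A. Maleki, and A. Montanari. The noise-sensitivity phase transition in compressed sensing. \emph{IEEE Trans. Inform. Theory}, 57, 2011.
\bibitem{FenEtal24} O. Feng, Y.-C. Kao, M. Xu, and R. Samworth. Optimal convex $M$-estimation via score matching. arXiv:2403.16688, 2024.
\bibitem{GamZad18} D. Gamarnik and I. Zadik. High dimensional linear regression using lattice basis reduction. \emph{NeurIPS}, 2018.
\bibitem{GamZad22} D. Gamarnik and I. Zadik. Sparse high-dimensional linear regression. Estimating squared error and a phase transition. \emph{Ann. Statist.}, 50, 2022.
\bibitem{GuoEtal24} Y. Guo, S. Ghosh, H. Weng, and A. Maleki. A note on the minimax risk of sparse linear regression. arXiv:2405.05344, 2024.
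\bibitem{GupEtal22} S. Gupta, J. Lee, E. Price, and P. Valiant. Finite-sample maximum likelihood estimation of location. arXiv:2206.02348, 2022.
\bibitem{GupEtal24} A. Gupte, N. Vafa, and V. Vaikuntanathan. Sparse linear regression and lattice problems. \emph{TCC}, 2024.
\bibitem{Hoe63} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58, 1963.
\bibitem{HubRon09} P. Huber and E. Ronchetti. \emph{Robust Statistics}, 2nd edition. Wiley, 2009.
\bibitem{KelEtal24} J. Kelner, F. Koehler, R. Meka, and D. Rohatgi. Lasso with latents: Efficient estimation, covariate rescaling, and computational-statistical gaps. \emph{COLT}, 2024.
\bibitem{KunEtal19} D. Kunisky, A. Wein, and A. Bandeira. Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
\bibitem{Loh17} P.-L. Loh. Statistical consistency and asymptotic normality for high-dimensional robust $M$-estimators. \emph{Ann. Statist.}, 45, 2017.
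\bibitem{Ran11} S. Rangan. Generalized approximate message passing for estimation with random linear mixing. \emph{ISIT}, 2011.
\bibitem{ReeEtal19} G. Reeves, J. Xu, and I. Zadik. The all-or-nothing phenomenon in sparse linear regression. \emph{COLT}, 2019.
\bibitem{SuCan16} W. Su and E. Cand\`es. SLOPE is adaptive to unknown sparsity and asymptotically minimax. \emph{Ann. Statist.}, 44, 2016.
\bibitem{ZhaEtal14} Y. Zhang, M. Wainwright, and M. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT}, 2014.
\end{thebibliography}

\end{document}
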